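\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sM}{\mathsf M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{\bf On-line convolution in $O(n\log n)$ arithmetic operations\\ and its application to discrete Volterra equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study on-line, or relaxed, convolution, in which each term of a product of two power series must be delivered before the next terms of the factors are revealed. Van der Hoeven showed in 2007 that $n$ terms can be obtained in $n\log n\,\exp(O(\sqrt{\log\log n}))$ arithmetic operations. We prove that, over the complex and the real numbers, the problem has exact arithmetic circuits of size $O(n\log n)$. This order is optimal. The method is based on a tower of quadrature rules with nodes in a ring of formal power series, and it removes the doubling of the data that occurs at each level of the known recursion. The optimal bound uses the recent power saving for the off-line Fourier transform. Without that ingredient, the same construction gives $O(n\log n\,(\log\log n)^{17})$ operations over every field. As an application, a discrete nonlinear Volterra equation with an arbitrary convolution kernel can be advanced through $n$ steps with $O(n\log n)$ arithmetic operations and $n$ evaluations of the nonlinearity.
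\end{abstract}

\section{Introduction}

Consider the causal convolution
\begin{equation}\label{conv}
z_i=\sum_{k=0}^{i}b_k\,a_{i-k},\qquad i=0,\dots,n-1,
\end{equation}
over a field $\F$, where $z_i$ has to be produced before $a_{i+1}$ and $b_{i+1}$ become available. This requirement arises whenever the next input depends on the last output. Examples are time stepping for Volterra equations, filtering inside a feedback loop, and the solution of recursive equations in power series. Let $\sR(n)$ be the least number of arithmetic operations that suffices for \eqref{conv}. Our goal is to determine the order of growth of $\sR(n)$. We first review what is known.

\subsection*{Divide-and-conquer methods}

Fischer and Stockmeyer (1974) showed that an off-line multiplication algorithm can be made on-line at the price of a factor $\log n$. One splits the lags $k$ into dyadic ranges and treats each range by products of blocks of the corresponding length. With the fast Fourier transform this gives $O(n\log^2n)$ operations. The scheme was developed for Volterra equations by Hairer, Lubich and Schlichte (1985), and for power series by van der Hoeven (2002) and Lebreton and Schost (2016). Faster methods, such as that of Lubich and Sch\"adle (2002), are approximate and need a kernel with special analytic structure.

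\subsection*{Multilevel evaluation}

The closest earlier result is due to van der Hoeven (2007), who proved that
\begin{equation}\label{vdh}
\sR(n)=O\Big(n\log n\;e^{2\sqrt{\log 2\,\log\log n}}\Big)
\end{equation}
when $\F$ has enough roots of unity. Van der Hoeven (2014) extended the method to all fields. The idea is to let many dyadic ranges share one transform. Each block of $m$ coefficients is replaced by its values at $2m$ points, and a shorter on-line convolution is carried out at every point. The amount of data therefore doubles at each level, and a recursion of depth $d$ pays a factor $2^d$. The bound \eqref{vdh} balances this factor against the cost of the transforms.

\subsection*{Fast off-line transforms}

OpenAI (2026, Theorem 1.1 and Corollary 1.2) proved the following result, which we shall use. For every $m$, the complex discrete Fourier transform of length $m$ can be computed exactly with $O(m(\log m)^{1-\delta})$ additions, subtractions and multiplications by input-independent constants, where $\delta=10^{-13}$. A much larger value of $\delta$ is reported by Yao and Liu (2026). Cheaper transforms allow a shallower recursion in van der Hoeven's method, but the depth stays unbounded and the factor $2^d$ remains.

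\subsection*{Lower bounds}

Paterson, Fischer and Meyer (1974) proved that on-line integer multiplication needs time $\Omega(n\log n)$ on multitape Turing machines. Clifford and Jalsenius (2011) obtained a cell-probe lower bound for on-line convolution by the information transfer method of P\u atra\c scu and Demaine (2006). The same counting argument gives $\sR(n)=\Omega(n\log n)$. The question is thus whether the unbounded extra factor in \eqref{vdh} is necessary.

\subsection*{The present approach}

We show that it is not: $\sR(n)=\Theta(n\log n)$ over $\C$ and $\mathbb R$. We keep van der Hoeven's tree of ranges of lags, but change what happens at its vertices. There are two new steps.

First, we do not ask that each evaluation point carry a correct convolution. Only a weighted sum over all points has to be correct, and we express this as a quadrature rule for a residue. When the blocks become $m$ times longer, every point is replaced by only $m/2$ new ones. Starting from a surplus of about $3\cdot2^d$ points per coefficient, we end with at most three. The surplus is large only near the root of the tree, where a fast transform can pay for it. To make the new points suitable for fast evaluation, we take them to be formal power series in an auxiliary variable $x$ that are close to a geometric progression.

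Second, the use of power series in $x$ would itself cost an unbounded factor, since the required precision grows with $d$. We show that a circuit of the shape that we need can work to high precision at a constant overhead near the leaves, where most of its gates lie.

Multiplication by evaluation on algebraic curves goes back to Chudnovsky and Chudnovsky (1988), and recursively defined towers of curves to Garcia and Stichtenoth (1995). The use of an infinitesimal parameter comes from the theory of approximate bilinear algorithms (see Bini, 1980). We borrow these ideas, but need no theorem from those papers.

Section \ref{sec:method} describes the construction and bounds its size. Section \ref{sec:opt} contains the main theorems and their optimality. Section \ref{sec:appl} treats Volterra equations, and Section \ref{sec:disc} discusses the scope of the results. The main proofs are in Section \ref{sec:proofs}. The Appendix supplies the standard facts on circuits and the lower bound.

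\section{On-line convolution via refinement of quadrature rules}\label{sec:method}

\subsection{Notations}

An \emph{arithmetic circuit} over $\F$ has inputs, constants from $\F$, and gates $+,-,\times$ with two arguments. Its size is the number of gates, and its outputs are regarded as formal polynomials. A circuit is \emph{linear} if one argument of every multiplication is a constant. An input \emph{reaches} a gate if a directed path leads from the former to the latter.

A circuit for \eqref{conv} is \emph{on-line} if neither $a_k$ nor $b_k$ reaches $z_i$ for $k>i$. It is \emph{semi-on-line} if this holds for the inputs $a_k$. The least sizes of such circuits are $\sR(n)$ and $\sS(n)$, respectively. One runs an on-line circuit by evaluating, at time $i$, the ancestors of $z_i$ that have not been evaluated yet.

Let $\sM(m)$ be the least number such that multiplication of a polynomial of degree less than $m$ by any fixed polynomial of degree less than $m$ has a linear circuit of size at most $\sM(m)$. Put
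\[
\mu(m)=\max\Big\{1,\ \max_{m'\le m}\sM(m')/m'\Big\}.
\]
By Cantor and Kaltofen (1991), $\mu(m)=O(\log m\log\log m)$ uniformly over all fields.

We write $\cO=\F[[x]]$, and $A^\times$ for the units of a ring $A$. For a Laurent series $\varphi\in\cO((t))$, the symbol $\Res\varphi$ denotes the coefficient of $t^{-1}$.

\subsection{Quadrature rules and their refinement}

A \emph{rule with block length $N$ and loss $e$} consists of the following objects.
\begin{itemize}
\item An $\cO$-module $V$ of polynomials in finitely many auxiliary variables, with coefficients in $\cO$.
\item A substitution of elements of $\cO[[t]]$ for these variables, written $F\mapsto F(t)$, together with series $y\in t^N\cO[[t]]^\times$ and $\omega\in\cO[[t]]^\times$.
\item A finite set $\cP$ of \emph{points}. Each $P\in\cP$ carries a substitution of elements of $\cO$ for the variables, written $F\mapsto F(P)$, a \emph{node} $y_P\in\cO^\times$ and a \emph{weight} $w_P\in x^{-e}\cO$.
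\end{itemize}
The rule has \emph{order} $s\ge0$ if, for every product $\Phi$ of three elements of $V$,
\begin{equation}\label{rule}
\Res\ \Phi(t)\,y^i\,\omega=\sum_{P\in\cP}w_P\,\Phi(P)\,y_P^{\,i}\qquad\text{for all integers } i<s.
\end{equation}
The negative values of $i$ are the ones needed to compute a convolution. For $0\le i<s$ the left-hand side vanishes. These $s$ linear relations are the surplus that we shall spend.

\begin{lemma}\label{lem:start}
Let $y_P$, $P\in\cP$, be $s+1$ distinct nonzero elements of $\F$. Put $Z(t)=\prod_P(1-t/y_P)$, and define $w_P\in\F$ by $1/Z(t)=\sum_Pw_P/(y_P-t)$. With $V=\cO$, $y=t$ and $\omega=1/Z$, this is a rule of order $s$, block length $1$ and loss $0$.
\end{lemma}

The next lemma passes to longer blocks. Start from a rule of order $s$, block length $N$ and loss $e$. Let $\eps=x^\ell$ with $\ell\ge1$. Let $Q\in\F[U]$ have degree $r\ge1$, satisfy $Q(0)=1$, and have $r$ distinct roots in $\F$, none of which is congruent to a node $y_P$ modulo $x$. Put
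\begin{equation}\label{R}
R(U)=U\Big(1+\frac{\eps}{Q(U)}\Big).
\end{equation}
As a power series, $R$ lies in $U\cO[[U]]^\times$. Hence there is a unique $u\in t^N\cO[[t]]^\times$ with $R(u)=y$. For an integer $m\ge1$, define
\begin{equation}\label{new}
\begin{gathered}
\widetilde V=\bigoplus_{k<m}V\,U^k,\qquad \widetilde y=u^m,\qquad \widetilde\omega=\frac{\omega}{Q(u)^{s+1}R'(u)},\\
\widetilde\cP=\{(P,v):P\in\cP,\ R(v)=y_P\},\qquad y_{(P,v)}=v^m,\qquad w_{(P,v)}=\frac{w_P}{Q(v)^{s+1}R'(v)} .
\end{gathered}
\end{equation}
The new variable $U$ is replaced by $u$ in the substitution of series, and by $v$ at the point $(P,v)$.

\begin{lemma}\label{lem:refine}
For each $P$, the equation $R(v)=y_P$ has $r+1$ distinct solutions, all in $\cO^\times$. One of them is congruent to $y_P$ modulo $x$. The others are of the form $\zeta(1+\eta)$ with $\eta\in\eps\cO$, one for each root $\zeta$ of $Q$. If $\widetilde s\ge0$ and
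\begin{equation}\label{budget}
m(\widetilde s+2)\le(r+1)(s+1),
\end{equation}
then \eqref{new} is a rule of order $\widetilde s$, block length $Nm$ and loss $e+s\ell$.
\end{lemma}

Thus the block length is multiplied by $m$, while the number of points is multiplied by $r+1$. The second factor may be smaller than the first.

\subsection{Decomposition of the convolution}

Fix an integer $B\ge16$ and a number $\nu\in\{1,2\}$. Let $n$ be a sufficiently large power of two, and let $d$ be the least integer with $B^d\ge\log_2n$. For $0\le j\le d$, define orders $s_j$, and for $j\ge1$ define precisions $\kappa_j$, by
\[
\begin{array}{lll}
\nu=2:&s_j=3(2^j-1),&\kappa_j=8\cdot4^j,\\[2pt]
\nu=1:&s_j=j,&\kappa_j=\text{the least power of two that is at least }4j^3.
\end{array}
\]
In both cases $s_0=0$, the $\kappa_j$ are nondecreasing powers of two, and for $j\ge1$
\begin{equation}\label{param}
s_j+1=\nu(s_{j-1}+2),\qquad s_j+1\le\kappa_j\le8\cdot4^j,\qquad \sum_{j=1}^d\frac1{\kappa_j}\le\sum_{j=1}^d\frac{s_j}{\kappa_j}\le\frac12 .
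\end{equation}
Put
\[
\kappa=\kappa_d,\qquad \cR=\cO/x^\kappa\cO,\qquad \pi_j=\frac{s_d+1}{\nu^{d-j}},\qquad \mu_j=\mu\big(2^{6B^j}\big).
\]
The number $\pi_j$ will be the number of points per coefficient at height $j$ of the tree. It is at most $3\cdot2^j$ if $\nu=2$, and it equals $d+1$ if $\nu=1$. Note also that $\kappa=O(\sqrt{\log n})$. In the rest of this section, implied constants depend only on $B$, and we assume that
\begin{equation}\label{order}
\F\text{ has a nonzero element $q$ whose multiplicative order is infinite or at least }n^3 .
\end{equation}

Call a linear circuit over $\cR$ \emph{staged} if its gates are divided into stages $d,d-1,\dots,1$ with the following properties. The inputs enter stage $d$ and the outputs leave stage $1$. Every wire stays within a stage or passes to the next one. Within each stage, a path meets at most four multiplications by constants that do not belong to $\F$. We write $S_j$ for the number of gates in stage $j$, and count an input or a copied value as a gate.

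\begin{proposition}\label{prop:dec}
Let $\bar n\le n$ be a power of two. There are $O(B^d\pi_0\bar n)$ triples of $\cR$-linear forms $(A_\sigma,A'_\sigma,A''_\sigma)$ such that
\begin{equation}\label{dec}
x^{\kappa/2}\sum_{i+k<\bar n}f_i\,g_k\,h_{i+k}=\sum_\sigma A_\sigma(f)\,A'_\sigma(g)\,A''_\sigma(h)
\end{equation}
for all $f,g,h\in\cR^{\bar n}$ with $g_k=0$ for $k<4^d$. Moreover:
\begin{enumerate}
\item[(a)] each of the three families of forms is computed by a staged circuit with
\[
S_j=O\big(B^{d-j}\,\pi_j\,\kappa_j^2\,\mu_j\,\bar n\big);
\]
\item[(b)] for every $\sigma$ there is an index $i_\sigma$ such that $A_\sigma$ is reached only by inputs $f_i$ with $i<i_\sigma$, and $A''_\sigma$ only by inputs $h_i$ with $i\ge i_\sigma$.
\end{enumerate}
\end{proposition}

\subsection{The cost of high precision}

An element of $\cR$ has $\kappa$ coefficients, and we can afford only $O(\kappa)$ operations in $\F$ for each gate of the last stage. The following lemma achieves this.

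\begin{lemma}\label{lem:sim}
Let $\tau_1,\dots,\tau_{12\kappa}$ be distinct elements of $\F$. For every staged circuit, there is a linear circuit over $\F$ of size $O(\kappa\sum_j\kappa_j^2S_j)$ with the following properties. It reads the coefficients of the inputs. For each output, it returns the values at $\tau_1,\dots,\tau_{12\kappa}$ of a polynomial of degree less than $4\kappa$ that is congruent to this output modulo $x^\kappa$. A coefficient of an input reaches these values only if that input reaches that output in the staged circuit.
\end{lemma}

We pack $\kappa/4$ consecutive samples into one element of $\cR$, and combine Proposition \ref{prop:dec} with Lemma \ref{lem:sim}. This gives our basic estimate.

\begin{proposition}\label{prop:size}
Under condition \eqref{order},
\begin{equation}\label{size}
\sS(n)=O\Big(n\log n\,\sum_{j=1}^d\pi_j\,\kappa_j^4\,\frac{\mu_j}{B^j}\Big).
\end{equation}
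\end{proposition}

\section{Asymptotic upper bounds and optimality}\label{sec:opt}

\subsection{Assumptions}

The optimal bound holds for fields with the following two properties.
\begin{itemize}
\item[{\bf(A1)}] $\F$ has a nonzero element of infinite multiplicative order.
\item[{\bf(A2)}] $\mu(m)=O((\log m)^{1-\delta})$ for some $\delta\in(0,1)$.
\end{itemize}
Assumption {\bf(A1)} holds in characteristic zero, with $q=2$. Assumption {\bf(A2)} holds for $\F=\C$ by the theorem of OpenAI (2026) quoted in the Introduction. Indeed, multiplication by a fixed polynomial takes two Fourier transforms of length $2m$ and a diagonal scaling. Separating real and imaginary parts gives {\bf(A2)} for $\F=\mathbb R$.

\subsection{Optimality of the circuits}

\begin{theorem}\label{th:main}
Under Assumptions {\bf(A1)} and {\bf(A2)}, one has $\sR(n)=O(n\log n)$. In particular, this holds over $\C$ and over $\mathbb R$.
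\end{theorem}

The next theorem needs neither assumption, and it does not rely on any improvement of the classical off-line algorithms.

\begin{theorem}\label{th:all}
Over every field, $\sR(n)=O\big(n\log n\,(\log\log n)^{17}\big)$.
\end{theorem}

The matching lower bound is the circuit form of the overlap argument of Paterson, Fischer and Meyer (1974). We include it for completeness.

\begin{proposition}\label{prop:low}
Let $n$ be a power of two. Over every field, $\sR(n)\ge\sS(n)\ge\frac14\,n\log_2n$. This remains true if division gates are allowed.
\end{proposition}

\begin{corollary}\label{cor:theta}
Over $\C$ and over $\mathbb R$, both $\sR(n)$ and $\sS(n)$ are of exact order $n\log n$.
\end{corollary}

\begin{remark}\rm
The two theorems use the surplus differently. For Theorem \ref{th:main} we take $\nu=2$, so that the number of points per coefficient halves at each level. The large values of $\pi_j$ and $\kappa_j$ near the root are then offset by the factor $\mu_j/B^j=O(B^{-\delta j})$. For Theorem \ref{th:all} no such factor is available. We take $\nu=1$, which keeps all overheads polynomial in the depth $d=O(\log\log n)$.
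\end{remark}

\section{Application: discrete Volterra equations}\label{sec:appl}

Discretization of a nonlinear Volterra equation with a convolution kernel on a uniform grid leads to a recursion
\begin{equation}\label{volt}
a_i=\phi_i\Big(\sum_{k=0}^{i-1}b_{i-k}\,a_k\Big),\qquad i=0,\dots,n-1 .
\end{equation}
The map $\phi_i$ includes the forcing term and, for an implicit method, the solution of a scalar equation. The sum in \eqref{volt} is output number $i-1$ of the convolution of $(a_k)$ with $(b_{k+1})$. It involves only values that are already known, so Theorem \ref{th:main} applies.

\begin{corollary}\label{cor:volt}
For an arbitrary real or complex kernel $b$ and arbitrary maps $\phi_i$, the solution of \eqref{volt} can be computed exactly with $O(n\log n)$ arithmetic operations and one evaluation of each $\phi_i$.
\end{corollary}

The method of Hairer, Lubich and Schlichte (1985) needs $O(n\log^2n)$ operations for this task. Taking $\phi_i(w)=(v_i-w)/D_{ii}$ shows also that the system $(D+T)a=v$ can be solved in $O(n\log n)$ operations, for any invertible diagonal matrix $D$ and any strictly lower triangular Toeplitz matrix $T$.

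\section{Discussion}\label{sec:disc}

We have determined the arithmetic complexity of on-line convolution over $\C$ and $\mathbb R$ up to a constant factor, and over every field up to a power of $\log\log n$. Each dyadic range of lags necessarily costs $\Omega(1)$ operations per sample, and our construction shows that $O(1)$ operations are enough on average.

These are statements about the size of circuits with exact arithmetic and unrestricted constants. All additions and all multiplications are counted, including multiplications by constants. The circuit and its constants depend only on $n$ and on the field, and we do not charge for preparing them. The implied constant in Theorem \ref{th:main} is enormous, because the proof takes $B^\delta\ge2^{10}$. We make no claim about numerical stability, and we have not tried to lower the exponent $17$ in Theorem \ref{th:all}.

It remains to decide whether $O(n\log n)$ can be reached over finite fields, where {\bf(A1)} fails, and for on-line integer multiplication on a Turing machine.

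\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemmas \ref{lem:start} and \ref{lem:refine}}

\noindent{\bf Proof of Lemma \ref{lem:start}.}
Here $\Phi$ is a constant. For $i<0$, the coefficient of $t^{-i-1}$ in $1/Z$ is $\sum_Pw_Py_P^i$, which is \eqref{rule}. At infinity, $1/Z=-\sum_{i\ge0}t^{-i-1}\sum_Pw_Py_P^i$. Since $1/Z=O(t^{-s-1})$, the inner sums vanish for $0\le i<s$. \qed

\medskip\noindent{\bf Proof of Lemma \ref{lem:refine}.}
\emph{Points and weights.} We have $R(U)-y_P=D(U)/Q(U)$, where
\[
D(U)=(U-y_P)Q(U)+\eps U .
\]
Modulo $x$, the polynomial $D$ has degree $r+1$ and has $r+1$ distinct nonzero roots in $\F$. By Hensel's lemma, it has $r+1$ distinct roots $v\in\cO^\times$, and $D'(v)$ is a unit at each of them. Since $R'(v)=D'(v)/Q(v)$,
\[
w_{(P,v)}=\frac{w_P}{Q(v)^sD'(v)} .
\]
If $v\equiv y_P$ modulo $x$, then $Q(v)$ is a unit. If $v\equiv\zeta$ for a root $\zeta$ of $Q$, then $Q(v)=\eps v/(y_P-v)$ is $\eps$ times a unit. In that case $Q(v)$ is also $v-\zeta$ times a unit, so $v/\zeta-1\in\eps\cO$. In both cases $w_{(P,v)}\in x^{-e-s\ell}\cO$. It is clear that $\widetilde y\in t^{Nm}\cO[[t]]^\times$ and $\widetilde\omega\in\cO[[t]]^\times$.

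\emph{The order.} A product of three elements of $\widetilde V$ is a sum of terms $\Phi U^k$, where $\Phi$ is a product of three elements of $V$ and $0\le k\le3m-3$. We must test such terms against $\widetilde y^{\,i}=u^{mi}$ with $i<\widetilde s$. The total exponent of $u$ is then at most $m(\widetilde s+2)-3$. By \eqref{budget}, it suffices to prove that
\begin{equation}\label{goal}
\Res\ \Phi(t)\,u^i\,\widetilde\omega=\sum_{(P,v)}w_{(P,v)}\,\Phi(P)\,v^i\qquad\text{for all integers }i\le(r+1)(s+1)-2 .
\end{equation}
Consider the rational function
\[
\Psi(\xi)=\sum_P\frac{w_P\Phi(P)}{y_P-\xi}
\]
over the field $\F((x))$. Property \eqref{rule} for nonnegative and for negative exponents gives, respectively,
\begin{equation}\label{psi}
\Psi(\xi)=O(\xi^{-s-1})\ \text{ at }\infty,\qquad
\Psi(\xi)=\sum_{k\ge0}\xi^k\,\Res\ \Phi(t)\,y^{-k-1}\omega\ \text{ at }0 .
\end{equation}
We apply the residue theorem to the rational differential
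\[
\Omega=\Psi(R(U))\,\frac{U^i}{Q(U)^{s+1}}\,dU .
\]
At a root of $Q$, the function $R$ has a simple pole. By \eqref{psi}, $\Psi(R(U))$ vanishes there to order at least $s+1$, so $\Omega$ is regular. At infinity we have $R(U)\sim U$, so the coefficient of $dU$ is $O(U^{i-(r+1)(s+1)})=O(U^{-2})$, and there is no residue. The term of $\Psi$ indexed by $P$ contributes the residue $-w_{(P,v)}\Phi(P)v^i$ at each solution $v$ of $R(v)=y_P$. The only other possible pole is $U=0$. Hence the right-hand side of \eqref{goal} equals the residue of $\Omega$ at $0$.

Define $\varphi=\sum_k\varphi_k\xi^k\in\cO((\xi))$ by $\varphi(R(U))=U^i/(Q(U)^{s+1}R'(U))$. Under the formal change of parameter $\xi=R(U)$, the differential $\Omega$ becomes $\Psi(\xi)\varphi(\xi)\,d\xi$. By \eqref{psi}, its residue at $0$ is
\[
\sum_{k\ge0}\varphi_{-k-1}\,\Res\ \Phi(t)\,y^{-k-1}\omega=\Res\ \Phi(t)\,\varphi(y)\,\omega ,
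\]
because nonnegative powers of $y$ give no residue. Since $\varphi(y)\omega=u^i\widetilde\omega$, this proves \eqref{goal}. \qed

\subsection{Proof of Proposition \ref{prop:dec}}

Lift the inputs to $\cO$. Define $\lambda_0=6$ and $\lambda_j=B\lambda_{j-1}-1$, so that $5B^j\le\lambda_j\le6B^j$. We build a tree whose root has height $d$, whose leaves have height $0$, and whose vertices have at most $B$ children.

A vertex of height $j$ carries a rule of order $s_j$. Its block length $N$ is a power of two dividing $\bar n$, and it has $\pi_jN$ points. The vertex also carries three expressions
\begin{equation}\label{data}
F=\sum_{0\le J<\bar n/N}F_J\,y^J,\qquad G=\sum_{0\le J<\bar n/N}G_J\,y^J,\qquad H=\sum_{1\le J\le\bar n/N}H_J\,y^{-J}
\end{equation}
with coefficients in $V$, such that
\begin{equation}\label{supp}
G_J=0\quad\text{unless}\quad4^j\le J<4^j\,2^{\lambda_j+1}.
\end{equation}
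The \emph{value} of the vertex is $\Res\,FGH\omega$, where the series of the rule are substituted for the auxiliary variables. The three circuits compute $F_J(P)$, $G_J(P)$ and $H_J(P)$ modulo $x^\kappa$, for all $J$ and $P$. They will satisfy the following condition:
\begin{equation}\label{causal}
\begin{aligned}
&F_J(P)\text{ is reached only by inputs $f_i$ with }i<N(J+1),\\
&H_J(P)\text{ is reached only by inputs $h_i$ with }i\ge N(J-1).
\end{aligned}
\end{equation}

\medskip\noindent{\bf Step 1. The root.}
Use Lemma \ref{lem:start} with $s=s_d$. Let $F=\sum f_it^i$ and $G=\sum g_kt^k$, and let $H$ be the polar part of $Z(t)\sum h_it^{-i-1}$. The value of the root is $\sum_{i+k<\bar n}f_ig_kh_{i+k}$. Condition \eqref{supp} holds because $\bar n\le2^{\lambda_d}$, and \eqref{causal} is immediate. The cost is $O(\pi_d\bar n)$ gates, all with constants in $\F$. We assign these gates to stage $d$.

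\medskip\noindent{\bf Step 2. The rules at the children.}
Take a vertex of height $j\ge1$ and write $\lambda=\lambda_{j-1}$. Since $\lambda_j+1=B\lambda$, the range \eqref{supp} is the disjoint union of the intervals
\[
\big[\,4^{j-1}m,\ 4^{j-1}m\,2^\lambda\big),\qquad m=4\cdot2^{l\lambda},\quad l=0,\dots,B-1 .
\]
Each of these $m$ satisfies $4\le m\le2^{6B^j}$. Let $G^{(m)}$ be the part of $G$ whose indices lie in the corresponding interval. If $Nm>\bar n$, then $G^{(m)}=0$ and no child is created. Otherwise we create a child by Lemma \ref{lem:refine}, with
\[
r=\frac m\nu-1,\qquad \eps=x^{\kappa/\kappa_j},\qquad Q(U)=\prod_{k<r}\Big(1-\frac U{\alpha q^k}\Big).
\]
Here $\alpha\in\F^\times$ is chosen so that no root of $Q$ is congruent to a node. At most $r\pi_jN\le(s_d+1)n<n^3$ values of $\alpha$ are excluded, so by \eqref{order} such a choice exists and the roots are distinct. By \eqref{param}, condition \eqref{budget} holds with $\widetilde s=s_{j-1}$. The child has $\pi_jN(r+1)=\pi_{j-1}Nm$ points, and its loss exceeds that of its parent by $s_j\kappa/\kappa_j$.

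\medskip\noindent{\bf Step 3. The data at the children.}
We have $y=R(u)$ and $\eps^{\kappa_j}=x^\kappa$. Hence, for every integer $J$,
\[
y^J\equiv u^J\sum_{k<\kappa_j}\binom Jk\eps^kQ(u)^{-k}\pmod{x^\kappa}.
\]
For an expression $X=\sum_JX_Jy^J$ with coefficients in $V$, put
\begin{equation}\label{change}
X^*=\sum_{k<\kappa_j}\eps^k\,Q(U)^{-k}\sum_J\binom JkX_J\,U^J .
\end{equation}
This is a Laurent series in $U$ with coefficients in $V$. After the substitution $U=u$, it is congruent to $X$ modulo $x^\kappa$. Define
\begin{equation}\label{child}
\widetilde F=F^*,\qquad \widetilde G=Q^{\kappa_j}\,(G^{(m)})^*,\qquad \widetilde H=Q^{s_j+1-\kappa_j}\,R'\,H^* .
\end{equation}
By the definition of $\widetilde\omega$,
\begin{equation}\label{same}
\Res\ \widetilde F\widetilde G\widetilde H\widetilde\omega\equiv\Res\ FG^{(m)}H\omega\pmod{x^\kappa}.
\end{equation}
All exponents of $U$ in $\widetilde F$ and $\widetilde G$ are nonnegative, and those in $\widetilde H$ are at least $-\bar n/N$. We discard the exponents $\ge\bar n/N$ in $\widetilde F$ and $\widetilde G$, and the exponents $\ge0$ in $\widetilde H$. This does not change the residue. Grouping the remaining terms into blocks of $m$ consecutive exponents writes the three series in the form \eqref{data}, with $\widetilde y=u^m$ and coefficients in $\widetilde V$.

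The factor $Q^{\kappa_j}$ makes $\widetilde G$ a polynomial in $U$. Its exponents are at least $4^{j-1}m$, and they are less than
\[
4^{j-1}m\,2^\lambda+\kappa_jr\le4^{j-1}m\,2^{\lambda+1},
\]
since $r<m$ and $\kappa_j\le32\cdot4^{j-1}\le4^{j-1}2^\lambda$. Thus \eqref{supp} holds at the child. By \eqref{same}, the value of a vertex is congruent modulo $x^\kappa$ to the sum of the values of its children.

\medskip\noindent{\bf Step 4. The cost of a child.}
The gates in this step form stage $j$. The operations \eqref{change} and \eqref{child} act on the coefficients $X_J$ by $\cO$-linear combinations. They can therefore be performed separately on the values at each point $P$ of the parent. There are $\pi_jN$ points, each with $\bar n/N$ values. Note that
\[
R'=1+\eps\,(Q-UQ')/Q^2 .
\]
At each point we thus need $O(\kappa_j^2)$ multiplications or divisions by fixed polynomials over $\F$ of degree less than $m$, together with $O(\kappa_j)$ scalings and additions per coefficient. By Lemma \ref{lem:std}(i), this takes $O(\kappa_j^2\mu_j\pi_j\bar n)$ gates in all. Each block of $m$ output coefficients is reached only by the same and earlier blocks, in the order of increasing exponents.

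For each $P$ and each block, we now have a polynomial $X(U)=\sum_{k<m}X_kU^k$ over $\cR$. It must be evaluated at the $r+1$ solutions of $R(v)=y_P$. At the solution congruent to $y_P$, we compute $\sum_kv^kX_k$ directly. At a solution $v=\zeta(1+\eta)$, we have $\eta^{\kappa_j}=0$ in $\cR$, and so
\[
X(v)=\sum_{i<\kappa_j}\eta^i\,\sum_{k<m}\binom kiX_k\,\zeta^k .
\]
For each $i$, the inner sums for all roots $\zeta$ form one evaluation on a geometric progression in $\F$. By Lemma \ref{lem:std}(ii), the cost is $O(\kappa_jm\mu_j)$ per polynomial, or $O(\kappa_j\mu_j\pi_j\bar n)$ in all.

A path through these computations meets at most three constants outside $\F$. They are a power of $\eps$ in \eqref{change}, the factor $\eps$ in $R'$, and one of $\eta^i$ or $v^k$.

The value $\widetilde F_J(P,v)$ is reached only through values $F_k(P)$ with $k<m(J+1)$. The block $\widetilde H_J$ contains the exponents from $-mJ$ to $-m(J-1)-1$. Hence $\widetilde H_J(P,v)$ is reached only through values $H_k(P)$ with $k-1\ge m(J-1)$. Therefore \eqref{causal} passes to the child.

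There are at most $B^{d-j+1}$ vertices of height $j-1$, which gives the bound on $S_j$ in (a).

\medskip\noindent{\bf Step 5. The leaves.}
At a leaf the order is $s_0=0$, and $G_K=0$ unless $1\le K<2^7$. The value of the leaf is the sum of the terms $\Res\,F_JG_KH_L\,y^{J+K-L}\omega$. Those with $L\le J+K$ vanish, and \eqref{rule} applies to all the others. Thus $x^{\kappa/2}$ times the value of the leaf equals
\begin{equation}\label{leaf}
\sum_{P,J,K}\Big(y_P^J\,F_J(P)\Big)\Big(x^{\kappa/2}w_P\,y_P^K\,G_K(P)\Big)\Big(\sum_{L>J+K}y_P^{-L}\,H_L(P)\Big).
\end{equation}
By \eqref{param}, the loss at a leaf is $\sum_js_j\kappa/\kappa_j\le\kappa/2$. Hence $x^{\kappa/2}w_P\in\cO$, and \eqref{leaf} can be reduced modulo $x^\kappa$ factor by factor. We take its three factors as $A_\sigma$, $A'_\sigma$ and $A''_\sigma$. Summation over all leaves gives \eqref{dec}.

Each leaf has $O(\pi_0\bar n)$ terms. Its factors are computed with $O(\pi_0\bar n)$ gates, using running sums for the third one. We add these gates to stage $1$. They put one more constant outside $\F$ on each path, so the circuits are staged and (a) holds. Finally, $K\ge1$ forces $L-1\ge J+1$. By \eqref{causal}, property (b) holds with $i_\sigma=N(J+1)$. \qed

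\subsection{Proof of Lemma \ref{lem:sim}}

Put $\kappa_0=1$ and $\ell_j=\kappa/\kappa_j$. In stage $j$, we represent an element of $\cR$ by a polynomial $p(x,Y)$ over $\F$ such that $\deg_Yp<\kappa_j$ and $p(x,x^{\ell_j})$ is congruent to that element modulo $x^\kappa$. The circuit does not store $p$ itself. It stores the $12\kappa$ polynomials $p(\tau_i,Y)$, each by its $\kappa_j$ coefficients. Since $\ell_d=1$, an input $\sum a_kx^k$ is represented by $\sum a_kY^k$, at no cost.

Additions, subtractions and multiplications by elements of $\F$ act coefficientwise. They cost $O(\kappa\kappa_j)$ and do not raise the largest degree in $x$.

Any other constant of $\cR$ has a representative $\gamma(x,Y)$ with $\deg_x\gamma<\ell_j$. We multiply by it and discard the multiples of $Y^{\kappa_j}$. This is legitimate because $x^{\ell_j\kappa_j}=x^\kappa$. The operation can be carried out separately at each $\tau_i$, at a total cost of $O(\kappa\kappa_j^2)$. It raises $\deg_x$ by less than $\ell_j$.

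When a value leaves stage $j$, we put $\rho=\kappa_j/\kappa_{j-1}$ and replace
\[
Y^{k+\rho J}\quad\text{by}\quad x^{k\ell_j}\,Y^J,\qquad0\le k<\rho .
\]
Since $\rho\ell_j=\ell_{j-1}$, the result is a valid representative for the next stage. This step can also be carried out separately at each $\tau_i$. It costs $O(\kappa\kappa_j)$ and raises $\deg_x$ by less than $\ell_{j-1}$.

After stage $1$, the variable $Y$ has disappeared. By the definition of a staged circuit and by \eqref{param}, the resulting polynomial in $x$ has degree less than
\[
\sum_{j=1}^d(4\ell_j+\ell_{j-1})\le\kappa+5\kappa\sum_{j=1}^d\frac1{\kappa_j}<4\kappa .
\]
Each gate has been replaced by a subcircuit that reads only the representatives of its own arguments. This proves the last assertion of the lemma. \qed

\subsection{Proof of Proposition \ref{prop:size}}

Put $\beta=\kappa/4$ and $\bar n=n/\beta$. We have $\beta4^d\le2\cdot16^d=O(\log n)$. Hence the lags $k<\beta4^d$ in \eqref{conv} can be treated directly with $O(n\log n)$ gates. From now on we assume that $b_k=0$ for these $k$.

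Introduce dual variables $c_0,\dots,c_{n-1}$, put $c_i=0$ for $i\ge n$, and define
\[
f_J=\sum_{k<\beta}a_{J\beta+k}\,x^k,\qquad g_J=\sum_{k<\beta}b_{J\beta+k}\,x^k,\qquad h_J=\sum_{k<2\beta}c_{J\beta+k}\,x^{2\beta-1-k}.
\]
Since $\kappa/2=2\beta$, the coefficient of $x^{\kappa-1}$ on the left-hand side of \eqref{dec} is
\[
\sum_{i+k<n}a_i\,b_k\,c_{i+k}=\sum_ic_iz_i .
\]
Apply Lemma \ref{lem:sim} to the three circuits of Proposition \ref{prop:dec}. For each $\sigma$ we obtain the values at $\tau_1,\dots,\tau_{12\kappa}$ of three polynomials, whose product has degree less than $12\kappa$. By Lagrange interpolation, the coefficient of $x^{\kappa-1}$ in this product is a fixed linear combination of its values at these points. Absorbing the coefficients of this combination into the middle factor, we get
\begin{equation}\label{scalar}
\sum_ic_iz_i=\sum_\theta E_\theta(a)\,E'_\theta(b)\,E''_\theta(c).
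\end{equation}
There are $O(\kappa B^d\pi_0\bar n)$ indices $\theta$. The $\F$-linear forms $E_\theta,E'_\theta,E''_\theta$ are computed by linear circuits of size
\[
O\Big(\kappa\bar n\sum_{j=1}^dB^{d-j}\pi_j\kappa_j^4\mu_j\Big).
\]
Since $\kappa\bar n=4n$, $B^d<B\log_2n$ and $\pi_0\le\pi_1$, both quantities are bounded by the right-hand side of \eqref{size}.

Now compute the products $E_\theta(a)E'_\theta(b)$ and feed them into the transpose of the circuit for the forms $E''_\theta$; see Lemma \ref{lem:std}(iii). By \eqref{scalar}, the outputs are $z_0,\dots,z_{n-1}$.

Suppose that $a_k$ reaches $z_i$. The path passes through a product $\theta$, which comes from some $\sigma$. Then $a_k$ reaches $E_\theta$, and $c_i$ reaches $E''_\theta$ in the circuit before transposition. Proposition \ref{prop:dec}(b) gives $k<\beta i_\sigma\le i$. Thus the circuit is semi-on-line. \qed

\subsection{Proof of Theorems \ref{th:main} and \ref{th:all}}

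By Lemma \ref{lem:semi} and padding with zeros, it suffices to prove the stated bounds for $\sS(n)$ when $n$ is a large power of two.

\medskip\noindent{\bf Proof of Theorem \ref{th:main}.}
Take $\nu=2$ and an integer $B$ with $B^\delta\ge2^{10}$. Assumption {\bf(A1)} gives \eqref{order}, and {\bf(A2)} gives $\mu_j=O(B^{(1-\delta)j})$. The $j$th term of the sum in \eqref{size} is therefore
\[
O\big(2^j\cdot4^{4j}\cdot B^{-\delta j}\big)=O(2^{-j}).
\]
The sum is bounded, and so $\sS(n)=O(n\log n)$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{th:all}.}
Take $\nu=1$ and $B=16$. Then $\pi_j=d+1$ and $\kappa_j<8j^3$, and the Cantor--Kaltofen bound gives $\mu_j=O(jB^j)$. The sum in \eqref{size} is $O(d^{15})$. Hence
\begin{equation}\label{fifteen}
\sS(n)=O\big(n\log n\,(\log\log n)^{15}\big)
\end{equation}
uniformly over all fields that satisfy \eqref{order}. This covers characteristic zero.

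In characteristic $p$, it is enough to build a circuit over $\F_p$. Let $k=3\log_2n+1$ and write $\F_{p^k}=\F_p[\vartheta]$. This field satisfies \eqref{order}. Put $k'=\lceil k/2\rceil$. The lags less than $k'$ cost $O(n\log n)$ gates by the direct formula.

For the remaining lags, cut $a$ and $b$ into blocks of $k'$ terms, and view each block as a polynomial in $\vartheta$. A product of two blocks has degree less than $k$, so its coefficients can be read off from its value in $\F_{p^k}$. The block of $b$ with index zero has been removed. Apply \eqref{fifteen} over $\F_{p^k}$ to the blocks of $a$ and to the blocks of $b$ shifted down by one. The length of this convolution is $O(n/k)$. Output block $J$ is reached only by the blocks of $a$ with index less than $J$, and it contributes only to the outputs $z_i$ with $i\ge Jk'$. The resulting circuit is thus semi-on-line.

Each operation in $\F_{p^k}$ takes $O(k\log k\log\log k)$ operations in $\F_p$, by the Cantor--Kaltofen bound and fast reduction modulo a fixed polynomial. The total is $O(n\log n\,(\log\log n)^{17})$. \qed

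\appendix
\section{Supplementary materials}

\subsection{Standard facts about circuits}

Part (ii) of the next lemma is the chirp transform of Bluestein (1970), in the form used by Bostan and Schost (2005). Part (iii) is the transposition principle; see B\"urgisser, Clausen and Shokrollahi (1997, Chapter 13).

\begin{lemma}\label{lem:std}
\begin{enumerate}
\item[(i)] Let $Q\in\F[U]$ have degree less than $m$, and cut a series into blocks of $m$ consecutive coefficients. Multiplication by $Q$, and division by $Q$ if $Q(0)=1$, have linear circuits with $O(\mu(m))$ gates per coefficient. In these circuits, each output block is reached only by the same and earlier input blocks.
\item[(ii)] Let $\alpha,q\in\F^\times$. The values of a polynomial of degree less than $m$ at the points $\alpha q^l$, $l<m$, are computed by a linear circuit of size $O(m\mu(m))$.
\item[(iii)] A linear circuit with $S$ gates, $I$ inputs and $I'$ outputs yields a linear circuit of size $O(S+I+I')$ for the transposed map. Input $\theta$ reaches output $i$ in the new circuit only if input $i$ reaches output $\theta$ in the old one.
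\end{enumerate}
The circuits in (i) and (ii) have constants in $\F$, so they also apply to data in $\cR$.
\end{lemma}

\noindent{\bf Proof.}
(i) Block $J$ of $QX$ is the low half of $QX_J$ plus the high half of $QX_{J-1}$. For $W=X/Q$, subtract the high half of $QW_{J-1}$ from $X_J$. Multiplying the result by $Q^{-1}$ modulo $U^m$ gives $W_J$.

(ii) The identity $kl=\binom{k+l}2-\binom k2-\binom l2$ reduces the evaluation to two diagonal scalings and one multiplication by a fixed polynomial of degree less than $2m$.

(iii) Each matrix entry is a sum, over the paths from an input to an output, of the products of the constants along the path. Reverse all wires, so that additions and branchings exchange their roles. \qed

\medskip
The following reduction is the usual dyadic decomposition, as in Fischer and Stockmeyer (1974) and van der Hoeven (2002, 2007).

\begin{lemma}\label{lem:semi}
If $n$ is a power of two, then $\sR(n)\le O(n)+3\sum_{l=0}^{\log_2n-1}\sS(2^{l+1})$.
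\end{lemma}

\noindent{\bf Proof.}
Apart from $a_0b_0$, group the terms $a_ib_k$ according to the interval $[2^l,2^{l+1})$ that contains $\max(i,k)$. The terms with $k<2^l$ contribute only to outputs of index at least $2^l$, and by then these $b_k$ are known. They are therefore handled by a semi-on-line product of two sequences of length $2^l$. After padding with zeros, this costs $\sS(2^{l+1})$. The terms with $i<2^l$ are treated symmetrically. The remaining terms contribute only to outputs of index at least $2^{l+1}$, by which time both factors are known. Adding up all contributions takes $O(n)$ gates. \qed

\subsection{Proof of Proposition \ref{prop:low}}

Take a semi-on-line circuit. Define the \emph{time} of a node to be the largest $i$ such that $a_i$ reaches it, or $-\infty$ if there is no such $i$. Time does not decrease along a wire. The input $a_i$ and the output $z_i$ both have time $i$.

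Consider a dyadic subinterval of $[0,n)$ with left half $I$ and right half $I'$, each of length $\ell$. The Jacobian matrix
\[
\big(\partial z_i/\partial a_k\big)_{i\in I',\,k\in I}=(b_{i-k})_{i\in I',\,k\in I}
\]
is nonsingular, since it becomes the identity when $b_\ell=1$ and the other $b_k$ vanish. Every path from $a_k$, $k\in I$, to $z_i$, $i\in I'$, contains exactly one wire that leads from a time in $I$ to a time in $I'$. By the chain rule, the Jacobian matrix is a sum of matrices of rank at most one, indexed by such wires. Hence there are at least $\ell$ of them.

No wire is counted for two different dyadic intervals. Summing over all intervals gives at least $\frac12n\log_2n$ wires, and each gate has two incoming wires. \qed

\end{document}
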